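\documentclass[11pt,twoside]{article}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}^\infty}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\In}{\mathsf{I}}
\newcommand{\re}{\operatorname{Re}}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{prop}[defin]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf The space $H^\infty$ fails the bounded approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
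In 1985 Bourgain and Reinov proved that the space $H^\infty$ of bounded analytic functions on the unit disc has the approximation property ``up to a logarithm'', and Jones proved that $H^1$ and $BMO$ have the uniform approximation property. Whether $H^\infty$ has the bounded approximation property remained open. We show that it does not: For every $n$ there is an $n$-dimensional subspace $E$ of $H^\infty$ such that each finite rank operator on $H^\infty$ which is the identity on $E$ has norm at least $c\,n^{1/5}$. The proof rests on a factorization through diagonal operators for positive kernels which map analytic functions to holomorphic martingales. As an application we obtain that the disc algebra and $L_1/H^1_0$ fail the uniform approximation property.
\end{abstract}

\section{Introduction}

In 1973 Enflo \cite{enflo} constructed a Banach space without the approximation property, and in 1981 Szankowski \cite{szankowski} showed that the space of all operators on $\ell_2$ is another example. For the space $H^\infty$ of bounded analytic functions on the unit disc the approximation problem has been open since the seventies, in its bounded as well as in its unbounded form; see \cite{pelczynski}, \cite{casazza} and \cite{brudnyi}. The disc algebra $A$ has a basis \cite{bochkarev}, and Fej\'er means give the metric approximation property of $A$ and of the predual $L_1/H^1_0$ of $H^\infty$. On $H^\infty$ itself, however, they converge only in the weak$^*$ topology.

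The strongest earlier results known to us are positive ones. Jones \cite{jones} proved that $H^1$ and $BMO$ have the uniform approximation property, and the same question for $A$ was left open. Bourgain and Reinov \cite{br} proved that the identity of $H^\infty$ can be approximated by finite rank operators, uniformly on any sequence $(f_n)$ with $\norm{f_n}\le 1/\log(n+1)$.

We settle the bounded problem in the negative. For each $n$ we find an $n$-dimensional subspace $E$ of $H^\infty$ such that every finite rank operator $T$ on $H^\infty$ with $T_{|E}=\mathrm{id}_E$ satisfies
$$
\norm{T}\ge c\,n^{1/5},
$$
where $c>0$ is an absolute constant. Hence $H^\infty$ fails the bounded approximation property, and $A$ and $L_1/H^1_0$ fail the uniform approximation property. Our argument does not decide whether $H^\infty$ has the approximation property without a bound on the norms.

The method resembles an argument of Defant, Masty{\l}o and Michels \cite{dmm}. They write an operator from a Hilbert space into a $2$-concave sequence space as a Hilbert space operator followed by a diagonal operator, using a variant of the Maurey--Rosenthal theorem \cite{maurey}. Then they freeze the first factor and vary the diagonal one, so that estimates for multipliers turn into estimates for operators. We factor positive kernels which map analytic functions to holomorphic martingales of a Brownian motion in $\C^m$. Here no concavity is available to supply the weights of the factorization, and in Section~3 we build them from two geometric means of the kernel.

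The factorization shows that, under such a kernel, an analytic function of one variable cannot follow $m$ Brownian motions at the same time. In Section~4 we extend this from positive kernels to complex ones, and so to all finite rank operators. On the other hand, lacunary polynomials can imitate $m$ Brownian motions by following them in turn, and in the limit this yields an operator for which the estimate is false. That operator therefore cannot be boundedly approximated by finite rank operators.

Several known ideas are used. Holomorphic martingales go back to Varopoulos \cite{varopoulos}. Lemma~\ref{first} is a variant of Uchiyama's lemma (see \cite{nikolski}). Our test functions come from the Rudin--Shapiro recursion, as in \cite{fournier}, and they are transferred by the usual Riesz products. Lemma~\ref{duality} is a form of the Gibbs variational principle, and the exponential damping in Lemma~\ref{complex} is modelled on the construction of McGehee, Pigno and Smith \cite{mps}.

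\section{Preliminaries}

All spaces are complex. For $x,y\in\C^m$ we put $x\cdot y=\sum_i x_iy_i$ and $\langle x,y\rangle=y^*x=x\cdot\bar y$, and $|x|$ is the Euclidean norm. We write $\D$ for the open unit disc, $\T$ for the circle and $d\zeta$ for the normalized Lebesgue measure on $\T$. With $d\sigma(z)=\frac2\pi\log\frac1{|z|}\,dx\,dy$ on $\D$, Green's formula reads
\begin{equation}\label{green}
\int_\T h\,d\zeta-h(0)=\int_\D\partial\bar\partial h\,d\sigma .
\end{equation}

A Banach space $X$ has the bounded approximation property if there is a constant $\lambda$ such that for every finite-dimensional $E\subset X$ some finite rank operator $T$ on $X$ satisfies $\norm{T}\le\lambda$ and $T_{|E}=\mathrm{id}_E$. It has the uniform approximation property if, in addition, the rank of $T$ can be bounded in terms of $\dim E$. See \cite{casazza} for these notions.

We need two results from Banach space theory. By a theorem of Wojtaszczyk \cite{woj}, $H^\infty$ is isomorphic to the space
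$$
X:=\ell_\infty(H^\infty)
$$
of all bounded sequences in $H^\infty$. This space is the dual of $Y:=\ell_1(L_1/H^1_0)$, which is a quotient of $L_1(\N\times\T)$. The principle of local reflexivity \cite{jrz} gives, for finite-dimensional subspaces $F\subset Y^{**}$ and $E\subset Y^*$, an operator $J:F\to Y$ with $\norm{J}\le2$ and $f(Jx'')=x''(f)$ for all $x''\in F$ and $f\in E$.

For stochastic calculus we refer to \cite{ry}. Let $B,m\in\N$, and let $Z=(Z_1,\dots,Z_m)$ be a complex Brownian motion on the time interval $[0,B]$, normalized by $\E|Z_i(t)|^2=t$. It is defined on $(\Omega,\PP)$, and $(\F_t)$ is its augmented filtration, with $\F_B$ the whole $\sigma$-field. By It\^o's representation theorem every martingale is continuous and has the form
\begin{equation}\label{ito}
M_t=M_0+\int_0^t u\cdot dZ+\int_0^t v\cdot d\bar Z .
\end{equation}
It is called holomorphic if $v=0$.

We denote by $\HH$ the space of all $h\in L_\infty(\Omega)$ for which $\E(h|\F_t)$ is holomorphic. Equivalently, $\E(hg)=0$ for all square integrable It\^o integrals $g=\int u\cdot dZ$. By It\^o's formula $\HH$ is an algebra on which all $\E(\cdot|\F_t)$ are multiplicative. Hence
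$$
\HH_b:=\{g\in\HH \mid \E(g|\F_b)=0\}
$$
is an ideal of $\HH$. By stopping, it is dense in the space of square integrable integrals $\int_b^B u\cdot dZ$. If $w\ge0$ is $\F_b$-measurable with $\E w=1$, then under $w\,\PP$ the process $Z$ is still a Brownian motion after time $b$, and the representation \eqref{ito} remains valid on $[b,B]$.

Finally we put
$$
\xi^b:=m^{-1/2}\big(Z(b)-Z(b-1)\big),\quad b=1,\dots,B,\qquad \Xi:=\max(1,|\xi^1|,\dots,|\xi^B|).
$$
The variable $|\xi^b|^2$ has mean $1$ and variance $1/m$, and $(|\xi^b|-1)^2\le(|\xi^b|^2-1)^2$. Therefore
\begin{equation}\label{xi}
\E\,\Xi\le 1+\sqrt{B/m}\le 2\qquad\text{whenever } m\ge B.
\end{equation}

\section{Factorization of positive analytic kernels}

In this section the time interval is $[0,1]$. We only assume that $Z$ is a Brownian motion for the filtration and that \eqref{ito} holds; the $\sigma$-field $\F_0$ need not be trivial.

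\begin{defin}\label{density}
An \emph{analytic density} is a family of functions
$$
p_t(z)=1+2\re\sum_{k=1}^N c_k(t)z^k,\qquad |z|\le1,\quad 0\le t\le1,
$$
such that the $\bar c_k$ are bounded holomorphic martingales and $p\ge\eta$ for some constant $\eta>0$. We write $dc_k=a_k\cdot d\bar Z$ and $a_t(z):=\sum_k a_k(t)z^k\in\C^m$.
\end{defin}

With $a_t'=\partial a_t$ we thus have
\begin{equation}\label{dp}
dp_t(z)=2\re\big(a_t(z)\cdot d\bar Z\big),\qquad d\big(\partial p_t(z)\big)=a_t'(z)\cdot d\bar Z .
\end{equation}
The following factorization is our main tool. Its constants do not depend on $m$, $N$ or $\eta$.

\begin{prop}\label{factor}
For every analytic density there are measurable functions $\alpha,\beta\ge0$ on $\D\times[0,1]\times\Omega$ such that, almost everywhere,
$$
|a'|^2=\alpha\beta,\qquad \int_\D\alpha\,d\sigma\le30,\qquad \E\int_0^1\beta\,dt\le30\,\E\,p_0(z).
$$
\end{prop}

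The proof is symmetric in the variables $z$ and $t$, which we call directions $1$ and $2$. We first fix a notation which covers both. Let $U$ be a function of $(z,t,\omega)$.

In direction $1$ the pair $(t,\omega)$ is fixed. We put $\nabla_1U=\partial U$ and $L_1U=\partial\bar\partial U$, and $\Av_1U$ is the Poisson integral of the values of $U$ on $\T$. Moreover, $\In_1U=\int_\D U\,d\sigma$ and $\kappa_1=1$.

In direction $2$ the point $z$ is fixed. For an It\^o process $U$ we let $\nabla_2U\in\C^m$ be the coefficient of $d\bar Z$, and $L_2U$ the coefficient of $dt$, in $dU$. We put $\Av_2U=\E(U_1|\F_t)$, where $U_1$ is the value at time $1$. Moreover, $\In_2U=\E\int_0^1U\,dt$ and $\kappa_2=\E\,p_0(z)$.

We say that $U$ is harmonic in direction $i$ if $L_iU=0$. We call it analytic in direction $i$ if in addition $\bar\partial U=0$ (for $i=1$), respectively $dU$ has no $dZ$-term (for $i=2$). The same rules then hold in both directions. If $\ell$ is real, $V$ is positive and harmonic, and $f$ is analytic with scalar or vector values, then
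\begin{gather}
Le^\ell=e^\ell\big(L\ell+|\nabla\ell|^2\big),\qquad L\log V=-|\nabla\log V|^2,\label{rule1}\\
L\big(|f|^2e^{-\ell}\big)=e^{-\ell}\big(|\nabla f-f\otimes\nabla\ell|^2-|f|^2L\ell\big).\label{rule2}
\end{gather}
The density $p$ is harmonic in both directions, and $p_t(0)=1$. So \eqref{green} on smaller discs, respectively It\^o's formula and localization, give
\begin{equation}\label{mass}
\In_i|L_iU|\le\kappa_i\qquad\text{if $0\le U\le p$ and $L_iU$ has constant sign.}
\end{equation}

From now on $\{i,j\}=\{1,2\}$. We define
$$
G_i:=\exp(\Av_i\log p),\qquad v_j:=\frac{\nabla_jp}{p},\qquad V_i:=\Av_i|v_j|^2 .
$$
By Jensen's inequality the geometric means satisfy $G_i\le p$. The function $\log p_t(z)$ depends smoothly on $z$ and on the vector $(c_k(t))$, which stays in a compact set. Hence $\nabla_j$ and $L_j$ may be interchanged with $\Av_i$, and all these functions have jointly measurable versions. This gives
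\begin{equation}\label{commute}
\nabla_j\log G_i=\Av_iv_j,\qquad L_j\log G_i=-V_i,\qquad L_i\log G_i=0 .
\end{equation}
By \eqref{dp} the function $f=\nabla_jp$ is analytic in direction $i$, and $|\nabla_if|=|a'|$. Consequently $\log|f|\le\Av_i\log|f|$, and another application of Jensen's inequality shows that
\begin{equation}\label{outer}
|\nabla_jp|\le G_i\sqrt{V_i}.
\end{equation}

\begin{lemma}\label{first}
With the convention $0/0=0$ we have
$$
\In_i\Big(\frac{|a'|^2}{G_iV_i}\Big)\le6\kappa_i .
$$
\end{lemma}

\begin{proof}
All derivatives are taken in direction $i$. Put $f=\nabla_jp$, $G=G_i$ and $V=V_i+\delta$ with $\delta>0$. The functions $\log G$ and $V$ are harmonic, so \eqref{rule1} and \eqref{rule2} yield
$$
L\Big(\frac{|f|^2}{GV}\Big)=\frac{|\nabla f-f\otimes(\nabla\log G+\nabla\log V)|^2+|f|^2|\nabla\log V|^2}{GV}.
$$
By \eqref{outer} we have $|f|^2/(GV)\le G$, and therefore
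$$
\frac{|f|^2|\nabla\log G|^2}{GV}\le G\,|\nabla\log G|^2=LG .
$$
Now the triangle inequality gives
$$
\frac{|\nabla f|^2}{GV}\le3\,L\Big(\frac{|f|^2}{GV}+G\Big).
$$
The function in brackets lies between $0$ and $2p$. We apply \eqref{mass} and let $\delta\to0$.
\end{proof}

The weight $G_iV_i$ has to be integrated in the other direction. This is possible on the set where $G_i$ is the smaller of the two means.

\begin{lemma}\label{second}
$\In_j\big(\mathbf 1_{\{G_i\le G_j\}}\,G_iV_i\big)\le24\kappa_j$.
\end{lemma}

\begin{proof}
Let
$$
D:=V_i-2\re\langle\Av_iv_j,v_j\rangle+|v_j|^2
$$
be the mean square deviation of $v_j$, with respect to $\Av_i$, from its value at the current point. By Minkowski's inequality $\sqrt{V_i}\le\sqrt D+|v_j|$.

From \eqref{rule1} and \eqref{commute} we obtain
\begin{align*}
-L_j\sqrt{G_ip}&=\sqrt{G_ip}\,\Big(\tfrac12V_i+\tfrac12|v_j|^2-\tfrac14|\Av_iv_j+v_j|^2\Big)\\
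&=\tfrac14\sqrt{G_ip}\,\big(D+V_i-|\Av_iv_j|^2\big)\ \ge\ \tfrac14\,G_iD
\end{align*}
and
$$
L_j\Big(\frac{G_j^2}p\Big)=\frac{G_j^2}p\big(|v_j|^2+|2\nabla_j\log G_j-v_j|^2\big)\ge\frac{G_j^2}p\,|v_j|^2 .
$$
Both $\sqrt{G_ip}$ and $G_j^2/p$ lie between $0$ and $p$. Hence by \eqref{mass}
\begin{equation}\label{two}
\In_j(G_iD)\le4\kappa_j,\qquad \In_j\Big(\frac{G_j^2}p\,|v_j|^2\Big)\le\kappa_j .
\end{equation}

Suppose now that $G_i\le G_j$. If $G_i\le p/2$, then \eqref{outer} gives $|v_j|\le\frac12\sqrt{V_i}$, so that $V_i\le4D$. If $G_i>p/2$, then also $G_j>p/2$, and $V_i\le2D+2|v_j|^2$ implies
$$
G_iV_i\le2G_iD+2p\,|v_j|^2\le2G_iD+8\,\frac{G_j^2}p\,|v_j|^2 .
$$
In both cases $G_iV_i\le4G_iD+8G_j^2|v_j|^2/p$, and the claim follows from \eqref{two}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{factor}]
Put
$$
(\alpha,\beta):=\Big(\frac{|a'|^2}{G_1V_1},\,G_1V_1\Big)\ \text{ on }\{G_1\le G_2\},\qquad
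(\alpha,\beta):=\Big(G_2V_2,\,\frac{|a'|^2}{G_2V_2}\Big)\ \text{ on }\{G_1>G_2\}.
$$
By Lemma~\ref{first} we have $a'=0$ almost everywhere on $\{V_i=0\}$, hence $\alpha\beta=|a'|^2$. The two lemmas give $\In_1\alpha\le30\kappa_1$ and $\In_2\beta\le30\kappa_2$.
\end{proof}

The proposition says that the integral operator with kernel $|a'|$ factors through $L_2(\D\times[0,1]\times\Omega)$, by means of the multipliers $\sqrt\alpha$ and $\sqrt\beta$. Any bounded diagonal operator may be inserted between the two factors, so that cancellation in the kernel plays no role. We use this in the following form.

\begin{cor}\label{absolute}
Let $x\ge0$ be a radial function on $\D$, and let $y\ge0$ be a function on $[0,1]\times\Omega$. Then for every analytic density
$$
\E\int_0^1\!\!\int_\D|a_t'(z)|\,x(z)\,y_t\,d\sigma\,dt\le30\,\Big(\int_\D x^2\,d\sigma\Big)^{1/2}\Big(\E\int_0^1y_t^2\,dt\Big)^{1/2}.
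$$
\end{cor}

\begin{proof}
Apply the Cauchy--Schwarz inequality to $\sqrt\beta\,x$ and $\sqrt\alpha\,y$. Since $p_0$ is harmonic with $p_0(0)=1$ and $x$ is radial, we have $\int p_0\,x^2\,d\sigma=\int x^2\,d\sigma$.
\end{proof}

\section{Finite rank operators on $H^\infty$}

We now come to the main result.

\begin{theo}\label{main}
There is a constant $c>0$ such that for every $n$ the space $H^\infty$ contains an $n$-dimensional subspace $E$ with the following property: Each finite rank operator $T$ on $H^\infty$ with $T_{|E}=\mathrm{id}_E$ satisfies $\norm{T}\ge c\,n^{1/5}$. In particular, $H^\infty$ fails the bounded approximation property.
\end{theo}

Throughout this section we fix $B\in\N$ and $m:=(100B)^4$, and we return to the Brownian motion on $[0,B]$ from Section~2. An analytic polynomial $\phi$ with values in $\C^m$ is called \emph{admissible} if $|\phi|\le1$ on $\T$ and the harmonic extension $\Phi$ of the matrix function $\phi\phi^*$ satisfies
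\begin{equation}\label{admissible}
\norm{\bar\partial\Phi(z)}\le x(z)\quad\text{for some radial $x$ with}\quad\int_\D x^2\,d\sigma\le110^2 .
\end{equation}
Operators are applied to $\C^m$-valued functions coordinatewise. The proof needs four lemmas, of which the first provides the operator that cannot be approximated.

\begin{lemma}\label{model}
There are admissible polynomials $\phi_j^b$ $(j\in\N,\ 1\le b\le B)$, contractions $R_j:H^\infty\to L_\infty(\Omega)$ and an ultrafilter $\mathcal U$ on $\N$ such that
$$
Qf:=\text{\rm weak$^*$-}\lim_{\mathcal U}R_jf_j,\qquad f=(f_j)\in X,
$$
defines a contraction $Q:X\to\HH$, and the elements $\phi^b:=(\phi^b_j)_j$ of $X^m$ satisfy
$$
\E\langle Q\phi^b,\xi^b\rangle=\frac{\sqrt\pi}{4\sqrt e}>\frac14,\qquad b=1,\dots,B.
$$
\end{lemma}

\begin{proof}
Fix $j$, and put $M=2^j$ and $\varepsilon=M^{-1/2}$. For $w\in\T^M$ define $r_0=0$, $s_0=1$ and
$$
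r_t=r_{t-1}+\varepsilon w_ts_{t-1},\qquad s_t=s_{t-1}-\varepsilon\bar w_tr_{t-1},\qquad 1\le t\le M .
$$
Each step applies $\sqrt{1+\varepsilon^2}$ times a unitary matrix. Hence $P:=r_M$ satisfies $|P|\le\sqrt e$, and a change of one variable changes $P$ by at most $2\varepsilon\sqrt e$. All exponents in the monomials of $P$ belong to $\{-1,0,1\}$, and in each monomial the last nonzero exponent is $1$. Every $s_t$ has mean $1$, so the coefficient of the monomial $w_t$ is $\varepsilon$.

We number the pairs $(t,i)$ with $1\le t\le BM$ and $1\le i\le m$ by $l=(t-1)m+i$, and put $N_l=8^l$. Let the $i$-th coordinate of $\phi_j^b(\zeta)$ be $(em)^{-1/2}P$, evaluated at the $M$ variables $\zeta^{N_l}$ with $l=(t-1)m+i$ and $(b-1)M<t\le bM$, in increasing order. This is an analytic polynomial, and $|\phi_j^b|\le1$ on $\T$.

To check \eqref{admissible}, regard $\phi^b_j(\phi_j^b)^*$ first as a function of $mM$ independent variables $w_l\in\T$. It has degree at most $2$ in each of them, and a change of one variable changes it by at most $\delta:=4/\sqrt{mM}$. So its martingale differences $\Phi_l$ have norm at most $\delta$. Let $\Phi_l^-$ be the part of $\Phi_l$ which contains $w_l^{-1}$ or $w_l^{-2}$. Then $\norm{\Phi_l^-}\le2\delta$.

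After the substitution $w_l=\zeta^{N_l}$, the negative frequencies of $\Phi_l$ are exactly those of $\Phi_l^-$, and their moduli lie between $N_l/2$ and $3N_l$. By Bernstein's inequality and the Schwarz lemma,
$$
\norm{\bar\partial\Phi(z)}\le x(z):=6\delta\sum_lN_l\,|z|^{N_l/2-1},
$$
where the sum runs over $mM$ indices. Since $\int|z|^{s-2}d\sigma=4/s^2$ for $s>0$, we get
$$
\int_\D x^2\,d\sigma=576\,\delta^2\sum_{l,l'}\frac{N_lN_{l'}}{(N_l+N_{l'})^2}\le576\,\delta^2\cdot mM\cdot\frac97<110^2 .
$$

Next let $\Delta_l:=Z_i(t/M)-Z_i((t-1)/M)$ and $\theta_l:=\Delta_l/|\Delta_l|$. The increments $\Delta_l$ are independent and rotation invariant, and $\E|\Delta_l|=\frac{\sqrt\pi}2\varepsilon$. Define
$$
R_jf:=\int_\T f(\zeta)\prod_l\big(1+\re(\theta_l\bar\zeta^{N_l})\big)\,d\zeta
=\sum_{\gamma\in\{-1,0,1\}^{BmM}}2^{-\sum|\gamma_l|}\,\hat f\Big(\sum_l\gamma_lN_l\Big)\,\theta^\gamma .
$$
The Riesz product is nonnegative with integral $1$, so $R_j$ is a contraction.

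If $f\in H^\infty$, then only $\gamma=0$ and those $\gamma$ whose last nonzero entry is $1$ occur in this sum. Let $l$ correspond to $(t,i)$, and let $u$ be bounded and $\F_{(t-1)/M}$-measurable. By rotation invariance, $\E(\theta^\gamma u\Delta_l)$ can be nonzero only if $\gamma_l=-1$ and all later entries vanish. Hence $\E(R_jf\cdot u\Delta_l)=0$.

It follows that $\E(g\,R_jf)=0$ whenever $g=u\,(Z_i(t_2)-Z_i(t_1))$, where $t_1<t_2$ are dyadic, $u$ is bounded and $\F_{t_1}$-measurable, and $j$ is large enough in terms of $t_1,t_2$. These $g$ span a dense subspace of the It\^o integrals with respect to $Z$. Therefore $Q$ takes its values in $\HH$ for any free ultrafilter $\mathcal U$.

Finally, $\E(\theta^\gamma\bar\Delta_l)$ vanishes unless $\theta^\gamma=\theta_l$. So for every $j$
$$
\E\langle R_j\phi_j^b,\xi^b\rangle=mM\cdot\frac12\cdot\frac{\varepsilon}{\sqrt{em}}\cdot\frac{\sqrt\pi\,\varepsilon}{2\sqrt m}=\frac{\sqrt\pi}{4\sqrt e}.\qedhere
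$$
\end{proof}

For $0\le b\le B$ let $\G_b$ be the linear span of the functions $\zeta^kg(\omega)$ on $\T\times\Omega$, where $k\ge0$ and $g\in\HH_b$. This is an algebra without unit. The next lemma is the only place where Section~3 enters.

\begin{lemma}\label{positive}
Let $\mu$ be a probability measure on $\T\times\Omega$ which is absolutely continuous with respect to $d\zeta\otimes\PP$ and annihilates $\G_b$. Then for every admissible $\phi$ and all integers $b'$ with $b<b'\le B$
$$
\int|\langle\phi(\zeta),\xi^{b'}\rangle|\,d\mu\le100\,m^{-1/4}=\frac1B .
$$
\end{lemma}

\begin{proof}
Let $\rho$ be the density of $\mu$, and let $w=\int\rho\,d\zeta$. We first show that $w$ is $\F_b$-measurable. For $t\ge b$ write $w_t:=\E(w|\F_t)=w_b+g_t+\bar g_t$ with $g_t=\int_b^tu\cdot dZ$. Let $\tau\le B$ be the first time at which $|g_t|=1$, with $\tau=B$ if there is none. Then $g_\tau\in\HH_b$, and
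$$
0=\int g_\tau\,d\mu=\E(w_\tau g_\tau)=\E|g_\tau|^2 .
$$
Hence $g=0$ and $w=w_b$. For the rest of the proof all expectations refer to $w\,\PP$.

Let $\gamma_k:=w^{-1}\int\bar\zeta^k\rho\,d\zeta$ for $k\ge1$, so that $|\gamma_k|\le1$. For all $g\in\HH_b$ we have $\E(\bar\gamma_kg)=\int\zeta^kg\,d\mu=0$. This means that the martingale of $\bar\gamma_k$ is holomorphic on $[b,B]$. For $N\in\N$ and $0<\eta<1$ put
$$
c_k(t):=(1-\eta)\Big(1-\frac k{N+1}\Big)\E(\gamma_k|\F_t),\qquad 1\le k\le N .
$$
By the positivity of the Fej\'er kernel these coefficients define an analytic density $p\ge\eta$ on the time interval $[b'-1,b']$. We rename this interval $[0,1]$ and put $\xi_t:=m^{-1/2}(Z(t)-Z(0))$, so that $\xi_1=\xi^{b'}$.

With $\Phi=\phi\phi^*$, It\^o's formula gives for each $\zeta\in\T$
$$
|\langle\phi,\xi_1\rangle|^2=\xi_1^*\Phi\,\xi_1=\frac{|\phi|^2}m+\frac2{\sqrt m}\re\int_0^1\xi_t^*\Phi\,dZ_t .
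$$
We multiply by $p_1(\zeta)$ and integrate. By \eqref{dp},
$$
\E\int_\T p_1\,|\langle\phi,\xi_1\rangle|^2\,d\zeta\le\frac1m+\frac2{\sqrt m}\,\Big|\E\int_0^1\xi_t^*\Big(\int_\T\Phi\,a_t\,d\zeta\Big)dt\Big| .
$$
Since $a_t$ is analytic with $a_t(0)=0$ and $\Phi$ is harmonic, \eqref{green} shows that
$$
\int_\T\Phi\,a_t\,d\zeta=\int_\D(\bar\partial\Phi)\,a_t'\,d\sigma .
$$
Now we apply Corollary~\ref{absolute} with $x$ from \eqref{admissible} and $y_t=|\xi_t|$. As $\E|\xi_t|^2\le1$, we obtain
$$
\E\int_\T p_1\,|\langle\phi,\xi_1\rangle|^2\,d\zeta\le\frac1m+\frac{2\cdot30\cdot110}{\sqrt m}\le\frac{10^4}{\sqrt m}.
$$
The function $|\langle\phi,\xi_1\rangle|^2$ is a trigonometric polynomial in $\zeta$ with integrable $\F_{b'}$-measurable coefficients. So the left hand side tends to $\int|\langle\phi,\xi^{b'}\rangle|^2d\mu$ as $N\to\infty$ and $\eta\to0$. The Cauchy--Schwarz inequality completes the proof.
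\end{proof}

To pass from positive measures to complex ones we use a standard duality argument, whose proof we include.

\begin{lemma}\label{duality}
Let $\nu$ be a finite positive measure, $\G$ a linear subspace of $L_\infty(\nu)$ and $u\in L_\infty(\nu)$ real. Assume that $\int u\,d\mu\le1$ for all probability measures $\mu\ll\nu$ which annihilate $\G$. Then
$$
\inf_{G\in\G}\int e^{u-\re G}\,d\nu\le e\,\norm\nu .
$$
\end{lemma}

\begin{proof}
We may assume that the infimum is positive, say $e^s$. The functional $\Lambda(v)=\log\int e^v\,d\nu$ is convex and continuous on the real space $L_\infty(\nu)$, and $\Lambda\ge s$ on $u+\re\G$. By the Hahn--Banach theorem there is a continuous linear functional $\varphi$ which vanishes on $\re\G$ and satisfies
\begin{equation}\label{hb}
\Lambda(v)\ge s+\varphi(v-u)\qquad\text{for all }v.
\end{equation}
Taking for $v$ large multiples of a negative function, we see that $\varphi$ is positive. Taking constants, we get $\varphi(1)=1$.

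If the sets $E_n$ decrease to a null set, then \eqref{hb} with $v=t\mathbf 1_{E_n}$ gives
$$
t\lim_n\varphi(\mathbf 1_{E_n})\le\Lambda(0)-s+\varphi(u)\qquad\text{for all }t>0,
$$
so the limit is $0$. Thus $\varphi$ is given by a probability measure $\mu\ll\nu$. This measure annihilates $\G$, because $\G$ is a complex subspace. Now \eqref{hb} with $v=0$ yields $s\le\Lambda(0)+1$.
\end{proof}

\begin{lemma}\label{complex}
Let $\psi^1,\dots,\psi^B$ be admissible, and put $k_b(\zeta,\omega):=\langle\psi^b(\zeta),\xi^b(\omega)\rangle$. Let $K$ be a function on $\T\times\Omega$ such that $\Xi K$ is integrable and $\int K(\zeta,\cdot)f(\zeta)\,d\zeta\in\HH$ for all analytic polynomials $f$. Then, with integrals over $d\zeta\otimes\PP$,
$$
\sum_{b=1}^B\Big|\int k_bK\Big|\le2e\int\Xi\,|K| .
$$
\end{lemma}

\begin{proof}
Let $f$ be an analytic polynomial and $g\in\HH_b$. The function $g\int Kf\,d\zeta$ lies in the ideal $\HH_b$, and $\xi^b$ is $\F_b$-measurable. Therefore $\int Kfg\,\bar\xi^b_i=0$ for all $i$. It follows that $\int k_bGK=0$ for all $G\in\G_b$. Since $\G_b$ is an algebra, the exponential series gives
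\begin{equation}\label{damp}
\int k_bK=\int k_b\,e^{-G}K,\qquad G\in\G_b .
\end{equation}

Put $h_b:=\min(1,|k_b|)$ and $u_b:=\sum_{b'>b}h_{b'}$, and let $\nu_b$ be the measure with density $|k_b|e^{-u_b}|K|$. By Lemma~\ref{positive} every probability measure $\mu\ll\nu_b$ which annihilates $\G_b$ satisfies $\int u_b\,d\mu\le1$. Hence \eqref{damp} and Lemma~\ref{duality} show that
$$
\Big|\int k_bK\Big|\le\inf_{G\in\G_b}\int e^{u_b-\re G}\,d\nu_b\le e\int|k_b|\,e^{-u_b}\,|K| .
$$
We have $|k_b|\le\Xi\,h_b$ and $h_b\le2(1-e^{-h_b})$. Consequently
$$
\sum_{b=1}^B|k_b|\,e^{-u_b}\le2\,\Xi\sum_{b=1}^B\big(e^{-u_b}-e^{-u_{b-1}}\big)\le2\,\Xi ,
$$
which gives the claim.
\end{proof}

The lemmas combine to the following estimate. Recall that the operator $Q$ itself has norm at most $1$.

\begin{prop}\label{finiterank}
Let $Q$ and $\phi^b$ be as in Lemma~\ref{model}. If $S:X\to\HH$ has finite rank and $S\phi^b=Q\phi^b$ for $b=1,\dots,B$, then
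$$
\norm S\ge\frac B{64e}.
$$
\end{prop}

\begin{proof}
Write $S=\sum_{l=1}^r x_l''\otimes h_l$ with $x_l''\in X^*=Y^{**}$ and linearly independent $h_l\in\HH$. Apply local reflexivity to the span of the $x_l''$ and the span of the coordinates of the $\phi^b$. We get $y_l=Jx_l''\in Y$ such that $S_0:=\sum_l y_l\otimes h_l$ satisfies $\norm{S_0}\le2\norm S$ and $S_0\phi^b=Q\phi^b$ for all $b$.

The function $y(\omega):=\sum_l h_l(\omega)y_l$ takes its values in a finite-dimensional subspace of $Y$, and $\norm{y(\omega)}\le\norm{S_0}$ almost surely. We lift it to $L_1(\N\times\T)$ as follows. Choose a linear lifting on this subspace and a sufficiently fine finite net in the ball of radius $\norm{S_0}$. Lift the points of the net with almost minimal norm, and lift the difference between $y(\omega)$ and the nearest such point linearly. This produces measurable functions $K_j$ on $\T\times\Omega$ with
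$$
S_0f=\sum_j\int_\T K_j(\zeta,\cdot)f_j(\zeta)\,d\zeta,\qquad \sum_j\int_\T|K_j(\zeta,\omega)|\,d\zeta\le2\norm{S_0}\quad\text{almost surely.}
$$

Applying $S_0$ to sequences with a single nonzero entry, we see that each $K_j$ satisfies the assumptions of Lemma~\ref{complex}. We use that lemma with $\psi^b=\phi_j^b$ and sum over $j$. By Lemma~\ref{model} and \eqref{xi},
$$
\frac B4\le\sum_b\E\langle S_0\phi^b,\xi^b\rangle=\sum_j\sum_b\int\langle\phi_j^b,\xi^b\rangle K_j\le2e\cdot2\norm{S_0}\cdot\E\,\Xi\le16e\norm S .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $E_B\subset X$ be the span of the coordinates of $\phi^1,\dots,\phi^B$. Its dimension is at most $Bm=10^8B^5$. If $T$ is a finite rank operator on $X$ which is the identity on $E_B$, then Proposition~\ref{finiterank} applied to $S=QT$ gives $\norm T\ge B/(64e)$.

For $n\ge10^8$ take the largest $B$ with $10^8B^5\le n$, and enlarge $E_B$ to an $n$-dimensional subspace. For smaller $n$ the bound $\norm T\ge1$ suffices. This proves the theorem for $X$, and hence for the isomorphic space $H^\infty$.
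\end{proof}

\section{Applications to the uniform approximation property}

The disc algebra has the metric approximation property. The next result shows that the ranks of the approximating operators cannot be controlled, even if we admit norms which grow like a small power of the dimension.

\begin{cor}\label{disc}
There is a constant $c>0$ such that for all $n,r\in\N$ the disc algebra $A$ contains an $n$-dimensional space $E$ of polynomials with the following property: Each operator $T$ on $A$ with rank at most $r$ and $T_{|E}=\mathrm{id}_E$ satisfies $\norm T\ge c\,n^{1/5}$. In particular, $A$ fails the uniform approximation property.
\end{cor}

\begin{proof}
Fix $B$ and $r$, and let $E_j$ be the span of the coordinates of $\phi_j^1,\dots,\phi_j^B$. Its dimension is at most $10^8B^5$. Suppose that for every $j$ there is an operator $T_j$ on $A$ of rank at most $r$ and norm at most $\lambda$ which is the identity on $E_j$. Choose de la Vall\'ee Poussin operators $D_j:H^\infty\to A$ of norm at most $3$ which fix $E_j$, and put
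$$
Sf:=Q\big((T_jD_jf_j)_j\big),\qquad f\in X .
$$
Then $\norm S\le3\lambda$ and $S\phi^b=Q\phi^b$ for all $b$.

The rank of $S$ is at most $r$. Indeed, for any $r+1$ elements of $X$ and each $j$, the images of their $j$-th entries under $T_jD_j$ satisfy a linear relation whose coefficient vector has norm $1$. The limit of these vectors along $\mathcal U$ gives a nontrivial relation between the images under $S$.

Proposition~\ref{finiterank} now yields $\lambda\ge B/(192e)$. So for $\lambda=B/(200e)$ some $E_j$ admits no such operator, and we finish as in the proof of Theorem~\ref{main}.
\end{proof}

\begin{cor}\label{duals}
The spaces $L_1/H^1_0$ and $A^*$ fail the uniform approximation property. All duals of $H^\infty$ of any order fail the bounded approximation property.
\end{cor}

\begin{proof}
By a theorem of Heinrich \cite{heinrich}, a Banach space has the uniform approximation property if and only if its dual has it. So the first claim follows from Theorem~\ref{main} and Corollary~\ref{disc}. The second one holds because the bounded approximation property passes from a dual space to its predual (see \cite{casazza}).
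\end{proof}

We close with what is not proved here. By the Kadec--Snobar theorem every $n$-dimensional subspace is the range of a projection of norm at most $\sqrt n$. So the best exponent in Theorem~\ref{main} lies between $1/5$ and $1/2$, and we do not know its value. Moreover, the test functions $e^{-G}$ in Lemma~\ref{complex} depend on the operator and do not range over a fixed compact set. For this reason our proof gives no information on approximation without a norm bound: Either $H^\infty$ fails the approximation property, or it is a dual space which has the approximation property but not the bounded one.

\end{document}
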